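\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title[Integrability of word measures]{Rank-independent integrability of word measures on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\En}{\mathsf{E}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\begin{document}
\begin{abstract}
We combine B\'ezout's theorem with a degeneration to flag varieties to show that a nontrivial word in independent Haar elements of a compact connected semisimple Lie group has a density in $L^{1+\epsilon}$, where $\epsilon>0$ depends only on the length of the word. The same holds over every local field of characteristic zero. The underlying bound for the log canonical threshold of the Jacobian ideal answers a question of I. Glazer, Y. I. Hendel and S. Sodin. It is optimal up to a logarithmic factor, and exactly optimal for words outside the commutator subgroup.
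\end{abstract}
\maketitle

\section{Introduction}
I. Glazer, Y. I. Hendel and S. Sodin studied (\cite{GHS}) two invariants of a dominant polynomial map $\phi$ over a local field of characteristic zero. The first, $\epsilon_\star(\phi)$, is the supremum of those $\epsilon$ for which $\phi$ sends every smooth compactly supported measure to a measure with density in $L^{1+\epsilon}$. The second is the log canonical threshold $\lct(\mc{J}_\phi)$ of the ideal generated by the maximal minors of $d\phi$. A nontrivial element $w$ of the free group $\mb{F}_r$ defines, for each connected semisimple group $G$, a word map $w:G^r\to G$. This map is dominant by a theorem of A. Borel (\cite{Bo}), so both invariants are positive. They asked (\cite[\S1.3]{GHS}) whether these invariants are at least $C\ell^{-\alpha}$, where $\ell$ is the length of $w$ and $C,\alpha>0$ depend neither on $w$ nor on $G$.

We show that this is so for every $\alpha>1$. If $w\ne1$ has length at most $\ell$, where $\ell\ge2$, then (Theorem \ref{main})
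$$\epsilon_\star(w)\ge\lct(\mc{J}_w)\ge\frac{1}{16\,\ell\log_2\ell}$$
for all $G$. If $w\notin[\mb{F}_r,\mb{F}_r]$, or if the Weyl group of $G$ contains $-1$, then (Theorem \ref{selfdual})
$$\epsilon_\star(w)\ge\lct(\mc{J}_w)\ge\frac{1}{2\ell-2},$$
and power words show that no larger constant is possible (Proposition \ref{sharp}). In particular, the word measures of $w$ on the groups $SU(N)$, $SO(N)$, $Sp(N)$ and $SL_N(\mb{Z}_p)$, $N\ge3$, all have densities in $L^{1+\epsilon}$ for one and the same $\epsilon>0$.

Several weaker regularity properties are known to hold uniformly in the rank. I. Glazer and Y. I. Hendel (\cite{GH}) bounded the log canonical thresholds of the individual fibers of word maps on $SL_N$. N. Avni, I. Glazer and M. Larsen (\cite{AGL}) proved small ball and Fourier estimates on $SU(N)$, and deduced that a convolution power depending only on $w$ has bounded density. The recent preprint \cite{Ch} extends the small ball estimates to all classical compact groups and studies mixing times. Estimates of these kinds do not control the integrability of the density itself. For example, consider the density $\bigl||x|-1\bigr|^{\delta-1}$ near the unit sphere of $\mb{R}^N$, where $N\ge4$ and $0<\delta<1$. It gives mass $O(R^{N-1})$ to balls of radius $R$ and its third convolution power is bounded, but it is not in $L^{1/(1-\delta)}$. We have to exclude such concentration along every hypersurface.

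Our starting point is the volume estimate of M. B. \c Stefan (\cite[Lemma 2.1]{Ste}): B\'ezout's theorem bounds the multiplicity in the area formula, one minor at a time, and so controls the volume swept out by a noncommutative polynomial in matrices. In \cite{Ste} the source is smaller than the target, and the outcome is an upper bound for free entropy. For a dominant map the same argument reduces the integrability of the density to negative moments of a single minor. The degree of that minor grows with the rank. We show that its singularities are bounded by the coordinates of its highest weight in the basis of fundamental weights, and that for a well chosen minor these coordinates stay bounded.

There are three further sections. In the next one we turn the ideas above into a criterion (Theorem \ref{crit}). In the third we verify the criterion in all cases except that of words in $[\mb{F}_r,\mb{F}_r]$ on $SL_N$. In that case the leading terms coming from $w$ and from $w^{-1}$ may cancel to high order. We compute this cancellation in the last section, and then draw the consequences for word measures.

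We now fix notation and state the results that we quote. The generators of $\mb{F}_r$ are $x_1,\ldots,x_r$, the set of letters is $\mc{A}=\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$, and $\bar u=u^{-1}$. The minors of $dw$ are taken in right invariant frames, and $|\mc{J}_w|$ is the maximum of their absolute values. For a nonzero ideal $\mc{J}=(F_1,\ldots,F_k)$ on a smooth affine complex variety $X$, $\lct(\mc{J})$ is the supremum of those $\epsilon$ for which $(\max|F_i|)^{-2\epsilon}$ is locally integrable. Throughout, $\mb{K}$ is a local field of characteristic zero, embedded in $\mb{C}$ as a field, with normalized absolute value $|\cdot|_{\mb{K}}$. If $X$ and the $F_i$ are defined over $\mb{K}$, then $(\max|F_i|_{\mb{K}})^{-\epsilon}$ is locally integrable on $X(\mb{K})$ for $0<\epsilon<\lct(\mc{J})$. Indeed, on a log resolution defined over $\mb{K}$ the integrand becomes locally a monomial with exponents greater than $-1$.

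We refer to \cite{KM} for Kawamata log terminal (klt) pairs. On a smooth variety, $(X,\epsilon\dv F)$ is klt if and only if $\epsilon<\lct(F)$. We use the following facts.
\begin{itemize}
\item[(A)] (B. Pasquier \cite{Pa}, E. Smirnov \cite{Sm}) Let $D$ be an effective $\mb{Q}$-divisor on a flag variety $Y$. If all coordinates of its class in the basis of Schubert divisors are less than $1$, then $(Y,D)$ is klt.
\item[(B)] (\cite[Theorems 5.22 and 5.50]{KM}) The variety underlying a klt pair is Cohen--Macaulay. Let $X$ be normal and Gorenstein, $S\subset X$ a normal Cartier divisor, and $D$ an effective $\mb{Q}$-Cartier $\mb{Q}$-divisor not containing $S$. If $(S,D|_S)$ is klt, then $(X,D)$ is klt near $S$.
\end{itemize}

The number $\lct(\mc{J}_w)$ is unchanged by isogenies, and for a product of groups it is the minimum over the factors. When estimating it we therefore take $G$ complex, semisimple and simply connected. We write $T$ for a maximal torus, $\omega_1,\ldots,\omega_n$ for the fundamental weights, and $\rho=\sum\omega_k$. The irreducible representation of highest weight $\lambda$ is $V_\lambda$, its character is $\chi_\lambda$, its dual is $V_{\lambda^*}$, and $\chi_k=\chi_{\omega_k}$. The discriminant $\Delta$ is the regular class function equal on $T$ to $\prod_\alpha(1-\alpha)$, the product being over all roots. The functions $\chi_1,\ldots,\chi_n$ are algebraically independent, and their Jacobian on $T$ in an invariant frame is a constant multiple of the Weyl denominator (\cite{St}). Its absolute value is thus a constant multiple of $|\Delta|^{1/2}$.

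\section{Polynomial maps and log canonical thresholds}
The goal of this section is a lower bound for $\lct(\mc{J}_w)$, and hence for $\epsilon_\star(w)$, in terms of the leading terms at infinity of the functions $\chi_k\circ w$. We begin with the counterpart for dominant maps of \cite[Lemma 2.1]{Ste}. In the next two statements $G$ is a connected semisimple group over $\mb{K}$, the set $\Omega\subset G(\mb{K})^r$ is compact, and integrals are taken with respect to Haar measures.

\begin{lem}\label{bez}
There is a constant $C$ such that, for all Borel functions $u\ge0$ on $G(\mb{K})$,
\begin{equation}\label{area}
\int_\Omega (u\circ w)\,|\mc{J}_w|_{\mb{K}}\le C\int_{G(\mb{K})}u .
\end{equation}
\end{lem}
\begin{proof}
Let $e=\dim G^r$. After covering $\Omega$ by finitely many compact sets, we may suppose that some regular functions $\xi_1,\ldots,\xi_e$ have independent differentials on $\Omega$. For $I\subset\{1,\ldots,e\}$ of cardinality $e-\dim G$, put $\phi_I=(w,\xi_I)$. The source and target of $\phi_I$ have the same dimension, and $|\mc{J}_w|_{\mb{K}}\le C_1\sum_I|\det d\phi_I|_{\mb{K}}$ on $\Omega$.

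The points of a fiber of $\phi_I$ at which $\det d\phi_I\ne0$ are isolated solutions of a polynomial system whose degrees do not depend on the fiber. By B\'ezout's theorem their number is at most a constant $C_2$. The change of variables formula gives
$$\int_\Omega(u\circ w)\,|\det d\phi_I|_{\mb{K}}\le C_2\vol(\xi_I(\Omega))\int u,$$
and we sum over $I$.
\end{proof}

The following consequence is a case of \cite[Theorem 1.1]{GHS}.

\begin{prop}\label{integ}
If $w\neq1$ and $0<\epsilon<\lct(\mc{J}_w)$, then the image under $w$ of the Haar measure on $\Omega$ has a density $f\in L^{1+\epsilon}(G(\mb{K}))$. Thus $\epsilon_\star(w)\ge\lct(\mc{J}_w)$.
\end{prop}
\begin{proof}
Since $|\mc{J}_w|_{\mb{K}}>0$ almost everywhere, (\ref{area}) shows that the density exists. Put $f_R=\min(f,R)$ and $A=\int f_R^{1+\epsilon}<\infty$. H\"older's inequality and (\ref{area}) give
$$A\le\int_\Omega(f_R\circ w)^\epsilon\le(CA)^{\frac{\epsilon}{1+\epsilon}}\Big(\int_\Omega|\mc{J}_w|_{\mb{K}}^{-\epsilon}\Big)^{\frac1{1+\epsilon}}.$$
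Hence $A\le C^\epsilon\int_\Omega|\mc{J}_w|_{\mb{K}}^{-\epsilon}<\infty$. Let $R\to\infty$.
\end{proof}

We return to complex simply connected groups. Equivariance under conjugation allows us to replace minors of size $\dim G$ by minors of size $n$.

\begin{lem}\label{red}
Let $\partial_1,\ldots,\partial_n$ be regular vector fields on $G^r$, and let $J=\det(\partial_i(\chi_k\circ w))$. On each compact subset of $G^r$ one has $|J|\,|\Delta\circ w|^{1/2}\le C|\mc{J}_w|$ for some constant $C$.
\end{lem}
\begin{proof}
Let $g=w(X)$, where $X$ lies in the compact set and $\Delta(g)\ne0$. The Lie algebra $\mathfrak g$ is the orthogonal sum, for the Killing form, of the kernel and the image of $1-\Ad g$. Choose orthonormal bases $(e_j)$ of the kernel and $(f_j)$ of the image for this bilinear form. Fix also an orthonormal basis $(\xi_s)$ of $\mathfrak g$, independent of $X$.

Put $v_i=dw_X(\partial_i)\in\mathfrak g$. The vector field of simultaneous conjugation by $\xi_s$ is sent by $dw_X$ to $(1-\Ad g)\xi_s$. Hence, for each set $S$ of $\dim G-n$ indices, the determinant of the vectors $v_1,\ldots,v_n$ and $(1-\Ad g)\xi_s$, $s\in S$, is $O(|\mc{J}_w|)$. Up to sign it equals
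$$\det\langle v_i,e_j\rangle\cdot\Delta(g)\cdot\det\langle\xi_s,f_j\rangle_{s\in S}.$$
By the Cauchy--Binet formula the squares of the last factors add up to $1$. For some $S$ that factor therefore has absolute value at least $2^{-\dim G}$. Finally, $d\chi_k$ vanishes on the image of $1-\Ad g$, so $J=\det\langle v_i,e_j\rangle\cdot\det(d\chi_k(e_j))$. The second factor has absolute value $c|\Delta(g)|^{1/2}$, where $c$ depends only on $G$. The inequality follows.
\end{proof}

\begin{defn}\label{init}
Let $t\mapsto t^H$ be a dominant cocharacter of $T$, and let $0\ne F\in\mb{C}[G]$. Then $F(gt^Hh)$ is a Laurent polynomial in $t$ with coefficients in $\mb{C}[G\times G]$. We denote its degree by $\deg F$ and its leading coefficient by $\ini F$. The weights of $\ini F$ are the characters of $T$ which occur in $\tau\mapsto(\ini F)(g\tau,h)$. For a simple root $\alpha$, $m_\alpha(F)$ is the maximum of $\langle\nu,\alpha^\vee\rangle$ over these weights $\nu$.
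\end{defn}

The next estimate does not involve the rank. Its proof uses V. L. Popov's contraction of $G$ (\cite{Po}). V. Alexeev and M. Brion (\cite{AB}) also studied singularities of pairs on reductive varieties by reduction to flag varieties.

\begin{prop}\label{weight}
If $M>0$ and $m_\alpha(F)\le M$ for every simple root $\alpha$, then $\lct(F)\ge1/M$.
\end{prop}
\begin{proof}
Write $F=\sum F_\lambda$, where $F_\lambda$ belongs to the space $R_\lambda$ of matrix coefficients of $V_\lambda$. The characters occurring in $\tau\mapsto F_\lambda(g\tau h)$ are weights of $V_\lambda$. If $F_\lambda\ne0$, then $\lambda$ itself occurs, since the two-sided translates of the projection onto the highest weight line span $\mathrm{End}\,V_\lambda$. Different $\lambda$ cannot cancel, because their contributions lie in different spaces $R_\lambda$ as functions of $g$. Thus every $\lambda$ which maximizes $\langle\lambda,H\rangle$ subject to $F_\lambda\ne0$ is a weight of $\ini F$. Replace $H$ by $kH+H'$, with $H'$ generic regular dominant and $k$ large. Then $H$ is regular, the maximum is attained at a unique $\mu=\sum\mu_i\omega_i$, and all $\mu_i\le M$.

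Consider the graded ring
$$\mc{R}=\bigoplus_{k\ge0}z^k\bigoplus_{\langle\lambda,H\rangle\le k}R_\lambda .$$
Let $Y=G/B\times B^-\backslash G$, where $B,B^-$ are the opposite Borel subgroups containing $T$. By the Borel--Weil theorem, $\ini$ identifies $R_\lambda$ with the space of sections of the line bundle $L_\lambda$ on $Y$ given by $\lambda$ on each factor. Since $\ini$ is multiplicative,
$$\mc{R}/z\mc{R}=\bigoplus_\lambda H^0(Y,L_\lambda).$$
This is the ring of regular functions on the total space $p:\mc{E}\to Y$ of $\bigoplus_iL_{\omega_i}^{-1}$. It is a normal domain, generated by the $R_{\omega_i}$. Put $\mc{X}=\mathrm{Spec}\,\mc{R}$ and $\mc{X}_0=\{z=0\}$. Then $\mc{X}\setminus\mc{X}_0=G\times\mb{C}^*$, and $\mc{X}$ is normal because the Cartier divisor $\mc{X}_0$ is.

The natural map $\pi:\mc{E}\to\mc{X}_0$ is proper, as the $L_{\omega_i}$ are globally generated. Let $\mc{E}_i$ be the divisor where the $i$-th fiber coordinate vanishes. The map $\pi$ is injective off $\bigcup\mc{E}_i$, so it is birational. It contracts each $\mc{E}_i$, because the $L_{\omega_j}$ with $j\ne i$ come from a smaller flag variety. From $K_Y=L_{-2\rho}$ and $\mc{O}(\mc{E}_i)=p^*L_{\omega_i}^{-1}$ we get $K_{\mc{E}}=p^*L_{-\rho}\sim\sum\mc{E}_i$. Hence $K_{\mc{X}_0}\sim0$ and $K_{\mc{E}/\mc{X}_0}=\sum\mc{E}_i$.

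Let $0<\epsilon<1/M$ be rational, and let $D\subset Y$ be the divisor of the section $F_\mu$. Then $\pi^*\dv F_\mu=p^*D+\sum\mu_i\mc{E}_i$, so
$$\pi^*(K_{\mc{X}_0}+\epsilon\dv F_\mu)=K_{\mc{E}}+\epsilon p^*D+\sum_i(\epsilon\mu_i-1)\mc{E}_i .$$
The pair $(Y,\epsilon D)$ is klt by (A), the map $p$ is smooth, and $\epsilon\mu_i-1<0$. Thus $(\mc{X}_0,\epsilon\dv F_\mu)$ is klt. In particular $\mc{X}_0$ is Cohen--Macaulay with trivial canonical class, so $\mc{X}_0$ and $\mc{X}$ are Gorenstein.

The homogeneous element $\tilde F=z^{\langle\mu,H\rangle}F$ of $\mc{R}$ restricts to $F_\mu$ on $\mc{X}_0$. By (B), the pair $(\mc{X},\epsilon\dv\tilde F)$ is klt near $\mc{X}_0$. Its non-klt locus is closed and $\mb{C}^*$-invariant. Since $\mc{R}$ is nonnegatively graded with $\mb{C}$ in degree zero, that locus, if nonempty, would contain the vertex, which lies in $\mc{X}_0$. So the pair is klt everywhere, and restriction to $G\times\mb{C}^*$ finishes the proof.
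\end{proof}

We apply Definition \ref{init} and Proposition \ref{weight} to the group $G^r$, with the same $H$ in each factor. That is, we substitute $X_s=g_st^Hh_s$ for $x_s$. The functions $\chi_\lambda\circ w$ depend only on the conjugacy class of $w$, so they can be computed from its cyclic reduction. Let $d_s^{\pm}$ be the number of occurrences of $x_s^{\pm1}$ in that reduction, and let $d=\max_s(d_s^++d_s^-)$. The next lemma is the familiar computation for products of proximal elements (compare \cite{Ti}).

\begin{lem}\label{prox}
If $H$ is regular, then $\ini(\chi_\lambda\circ w)$ has the single weight $(d_s^+\lambda+d_s^-\lambda^*)_{1\le s\le r}$, and $\deg(\chi_\lambda\circ w)=\sum_s\langle d_s^+\lambda+d_s^-\lambda^*,H\rangle$.
\end{lem}
\begin{proof}
Let $P^+,P^-$ be the projections of $V_\lambda$ onto its highest and lowest weight lines. The leading terms of $X_s$ and $X_s^{-1}$ on $V_\lambda$ are $t^{\langle\lambda,H\rangle}g_sP^+h_s$ and $t^{\langle\lambda^*,H\rangle}h_s^{-1}P^-g_s^{-1}$. They have rank one, and weights $\lambda$ and $\lambda^*$ in the $s$-th factor. The trace of their product along $w$ is a product of matrix coefficients of $V_\lambda$, one for each pair of cyclically consecutive letters. These are evaluated at $h_sg_{s'}$ or $g_s^{-1}h_{s'}^{-1}$, or, with $s\ne s'$, at $h_sh_{s'}^{-1}$ or $g_s^{-1}g_{s'}$. Each of these arguments ranges over all of $G$, so no factor vanishes identically.
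\end{proof}

\begin{thm}\label{crit}
Let $w\ne1$, let $H$ be dominant, and let $\Psi_1,\ldots,\Psi_n$ be a basis of the linear span of $\chi_1\circ w,\ldots,\chi_n\circ w$. Suppose that $\ini\Psi_1,\ldots,\ini\Psi_n$ are algebraically independent. If $M>0$ and $\sum_km_\alpha(\Psi_k)\le M$ for every simple root $\alpha$ of $G^r$, then
$$\lct(\mc{J}_w)\ge\frac1{M+d}.$$
\end{thm}
\begin{proof}
The map $(g,h)\mapsto gt^Hh$ intertwines the flow $(g,h)\mapsto(e^{y\xi}g,he^{y\eta})$ on $G^r\times G^r$ with the flow $X\mapsto e^{y\xi}Xe^{y\eta}$ on $G^r$. The vector fields of the former flows span every tangent space and commute with $g\mapsto g\tau$. By algebraic independence, there are $n$ of them with $\det(\partial_i\ini\Psi_k)\ne0$. For the corresponding fields on $G^r$, the function $J=\det(\partial_i\Psi_k)$ satisfies $\ini J=\det(\partial_i\ini\Psi_k)$. Each weight of $\ini J$ is thus a sum of one weight from each $\ini\Psi_k$. Proposition \ref{weight} gives $\lct(J)\ge1/M$.

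The discriminant is $\pm\chi_{2\rho}$ plus a combination of characters $\chi_\lambda$ with $\lambda<2\rho$. For a regular cocharacter, Lemma \ref{prox} shows that $\ini(\Delta\circ w)$ has the single weight $(2(d_s^++d_s^-)\rho)_s$. Hence $\lct(\Delta\circ w)\ge1/(2d)$.

By Lemma \ref{red}, $|\mc{J}_w|^{-2\epsilon}$ is locally $O(|J|^{-2\epsilon}|\Delta\circ w|^{-\epsilon})$. H\"older's inequality, with exponents $(M+d)/M$ and $(M+d)/d$, shows that this is locally integrable when $\epsilon(M+d)<1$.
\end{proof}

\section{Word maps with independent leading weights}
In this section we treat the cases in which Theorem \ref{crit} applies to the functions $\chi_k\circ w$ themselves, mainly because their weights are linearly independent. Recall that $-1$ belongs to the Weyl group exactly when $\lambda^*=\lambda$ for all $\lambda$. Among simple groups this fails only in the types $A_n$ with $n\ge2$, $D_n$ with $n$ odd, and $E_6$.

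\begin{thm}\label{selfdual}
Let $w\ne1$ have length at most $\ell$, where $\ell\ge2$. If $w\notin[\mb{F}_r,\mb{F}_r]$, or if the Weyl group of $G$ contains $-1$, then $\lct(\mc{J}_w)\ge1/(2\ell-2)$.
\end{thm}
\begin{proof}
Take $H$ regular and $\Psi_k=\chi_k\circ w$. Under either hypothesis, the linear map $\lambda\mapsto d_s^+\lambda+d_s^-\lambda^*$ is injective for some $s$. By Lemma \ref{prox}, distinct monomials in the $\ini\Psi_k$ then have distinct weights, so these functions are algebraically independent. Their weights add up to $((d_s^++d_s^-)\rho)_s$. We may take $M=d$, and we obtain $\lct(\mc{J}_w)\ge1/(2d)$.

One has $d\le\ell-1$ unless $w=x_s^{\pm\ell}$. In that case $\mc{J}_w$ is generated by
\begin{equation}\label{power}
F(X_s)=\det(1+\Ad X_s+\cdots+\Ad X_s^{\ell-1}).
\end{equation}
This class function equals $\ell^n\prod_\alpha(1+\alpha+\cdots+\alpha^{\ell-1})$ on $T$. It is therefore $\ell^n\chi_{2(\ell-1)\rho}$ plus lower characters, and Proposition \ref{weight} applies with $M=2\ell-2$.
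\end{proof}

\begin{prop}\label{DE}
If $w\ne1$ and $G$ is of type $E_6$, or of type $D_n$ with $n\ge5$ odd, then $\lct(\mc{J}_w)\ge1/(12d)$.
\end{prop}
\begin{proof}
We take again $\Psi_k=\chi_k\circ w$. For $E_6$ let $H=0$. The functions $\ini\Psi_k=\Psi_k(gh)$ are independent by Borel's theorem. A weight of $V_{\omega_k}$ pairs with any coroot to at most $\langle\omega_k,\theta^\vee\rangle$ in absolute value, where $\theta$ is the highest root. These numbers add up to $11$, so we may take $M=11d$.

For $D_n$, consider the homomorphism $G_1\times G_2=\mathrm{Spin}_{2n-6}\times\mathrm{Spin}_6\to G$, and let $H=(2n-6,\ldots,4,2,0,0,0)$ in the standard coordinates. This is a regular dominant cocharacter of $G_1$, whose Weyl group contains $-1$. Since $-H$ is conjugate to $H$, we have $\deg\Psi_k\le\ell\langle\omega_k,H\rangle$.

The top eigenspace of $H$ in $V_{\omega_k}$ is irreducible under the centralizer of $H$. It therefore lies in a single irreducible $G_1\times G_2$-summand $V_k'\otimes V_k''$, whose highest weight is the restriction of $\omega_k$. Take $g_s=g_s'Y_s$, with $g_s',h_s\in G_1$ and $Y_s\in G_2$. By Lemma \ref{prox} for $G_1$, the coefficient of $t^{\ell\langle\omega_k,H\rangle}$ in $\Psi_k$ restricts to
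$$\ini(\chi_{V_k'}\circ w)(g',h)\cdot\chi_{V_k''}(w(Y)).$$
For $k\le n-3$, the module $V_k''$ is trivial, and the highest weights of the $V_k'$ are linearly independent. The last three $V_k''$ are the fundamental representations of $G_2$. Lemma \ref{prox} and Borel's theorem for $G_2$ show that these $n$ functions are algebraically independent. Hence so are the $\ini\Psi_k$.

For $k\le n-3$, the module $V_{\omega_k}$ is self-dual and its top eigenspace is a line, so each letter contributes $\omega_k$ to the weight of $\ini\Psi_k$. The weights of the three remaining representations have standard coordinates in $[-1,1]$, so they pair with coroots to at most $2$ in absolute value. We may take $M=d+6d$.
\end{proof}

\subsection{Optimality for power words}
\begin{prop}\label{sharp}
Let $w=x_1^\ell$, with $\ell\ge2$. On $SL_{e\ell}(\mb{C})$, both $\lct(\mc{J}_w)$ and $\epsilon_\star(w)$ are at most $(1+\frac1e)/(2\ell-2)$. On $SU(\ell)$, the density of the word measure is not in $L^{1+1/\ell}$.
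\end{prop}
\begin{proof}
We may take $r=1$. Let $F$ be as in (\ref{power}), and let $f$ be the density of Proposition \ref{integ}. By change of variables, $f\circ w\ge|F|_{\mb{K}}^{-1}$ almost everywhere on $\Omega$. Hence $\int f^{1+\epsilon}\ge\int_\Omega|F|_{\mb{K}}^{-\epsilon}$, and it suffices to study $F$.

Since $F$ is invariant under scalars, we may work in $GL_{e\ell}(\mb{C})$, near the companion matrix of $(z^\ell-1)^e$. There the characteristic polynomial map is a submersion, and the eigenvalues $\lambda$ form $\ell$ clusters. Let $P_i$ be the monic polynomial of degree $e$ whose roots are the numbers $\lambda^\ell-1$ from the $i$-th cluster. The coefficients of the $P_i$ are part of a local coordinate system, and $F$ is a unit times $\prod_{i\ne j}\mathrm{Res}(P_i,P_j)$. Give the roots weight one. The product is then homogeneous of degree $\ell(\ell-1)e^2$, in coordinates of total weight $\ell e(e+1)/2$. By scaling, $\lct(F)$ is at most the second number divided by the first.

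In $SU(\ell)$, take a matrix whose eigenvalues are the $\ell$-th roots of $(-1)^{\ell-1}$. Near it, $F$ depends on $\ell-1$ real coordinates and vanishes to order $\ell(\ell-1)$. So $|F|^{-1/\ell}$ is not integrable.
\end{proof}

\section{Word maps on special linear groups}
It remains to consider $G=SL_N$ and $1\ne w\in[\mb{F}_r,\mb{F}_r]$. Here $\chi_k=\tr\wedge^k$ and $\chi_{N-k}\circ w=\chi_k\circ\bar w$. The leading terms of $\chi_k\circ w$ and $\chi_{N-k}\circ w$ have the same weight, and they may even be equal. We show that the order of cancellation is governed by the shortest subword which distinguishes $w$ from $\bar w$.

The hypotheses of Theorem \ref{crit} depend only on the conjugacy class of $w$, so we take $w=a_1\cdots a_\ell$ cyclically reduced. For a reduced word $u$ of length $|u|\le\ell$, let $\#_u(w)$ be the number of $i\in\mb{Z}/\ell$ with $a_{i+1}\cdots a_{i+|u|}=u$, and put
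$$c_u=\#_u(w)-\#_u(\bar w).$$
Then $c_u=0$ when $|u|=1$. Also $c_w\ne0$, because $w$ is not conjugate to its inverse. Let $m+2$ be the least length of a word $u$ with $c_u\ne0$, so that $0\le m\le\ell-2$.

We use cocharacters $H=(H_1\ge\cdots\ge H_N)$ with $H_{N+1-i}=-H_i$, together with a permutation matrix $\sigma$ such that $\sigma^2=1$ and $\sigma t^H\sigma=t^{-H}$. Put $g_{x_s}=g_s$ and $g_{\bar x_s}=h_s^{-1}\sigma$. Each letter $a$ then takes the value $g_at^H\sigma g_{\bar a}^{-1}$, and
\begin{equation}\label{transfer}
\chi_k\circ w=\tr\wedge^k\big(t^HK_{a_1a_2}\,t^HK_{a_2a_3}\cdots t^HK_{a_\ell a_1}\big),
\end{equation}
where $K_{ab}=\sigma g_{\bar a}^{-1}g_b$. The same formula holds for $\bar w$. Rescaling the $g_a$ does not change the value of $w$, so in questions of algebraic independence we let $(g_a)$ range over $GL_N^{\mc{A}}$. We write $\det_k$ for the upper left $k\times k$ minor.

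\begin{prop}\label{mzero}
If $m=0$, then $\lct(\mc{J}_w)\ge1/(2d)$.
\end{prop}
\begin{proof}
Take $H$ regular, so that $\sigma$ is antidiagonal, and let $\Psi_k=\chi_k\circ w$. Let $[b,a]_k$ be the determinant formed by the first $k$ columns of $g_b$ and the first $N-k$ columns of $g_a$. Then $\det_kK_{ab}=\pm[b,\bar a]_k/\det g_{\bar a}$. For $k<N/2$, formula (\ref{transfer}) gives
$$R_k:=\frac{\ini\Psi_k}{\ini\Psi_{N-k}}=\pm\prod_{b\ne\bar a}[b,\bar a]_k^{\,c_{ab}}.$$
The polynomials in this product are irreducible and have distinct multidegrees.

Fix $a,b$ with $c_{ab}\ne0$, and consider the flow which adds a multiple of column $k+1$ of $g_b$ to column $k$. It fixes $R_{k'}$ for $k'\ne k$, $k'<N/2$. It does not fix $R_k$, since it moves the component $[b,\bar a]_k=0$ of the divisor of $R_k$. The $R_k$ are therefore algebraically independent. They have weight zero, while the $\ini\Psi_k$ with $k\le N/2$ have linearly independent weights. Hence all the $\ini\Psi_k$ are algebraically independent, and Theorem \ref{crit} applies with $M=d$.
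\end{proof}

Assume from now on that $m\ge1$. Put $q=\lfloor\log_2\ell\rfloor+2$ and write $N=2pq+q_0$, with $p\ge0$ and $1\le q_0\le2q$. Split the coordinates into consecutive blocks,
$$\mb{C}^N=E_p\oplus\cdots\oplus E_0\oplus\cdots\oplus E_{-p},\qquad E_0=\mb{C}^{q_0},\quad E_j=\mb{C}^q\ \ (j\ne0).$$
Let $t^H$ act on $E_j$ by $t^j$, and let $\sigma$ map $E_j$ to $E_{-j}$ by the identity matrix. Put $k_j=(p-j+1)q$ for $1\le j\le p+1$, and $\delta_k=H_1+\cdots+H_k=\delta_{N-k}$.

The energy of a $k$-element set $I\subset\{1,\ldots,N\}$ is the nonnegative integer $\En(I)=\delta_k-\sum_{i\in I}H_i$. We regard $\En$ as a diagonal operator on $\wedge^k\mb{C}^N$, so that $\wedge^kt^H=t^{\delta_k}z^{\En}$ with $z=1/t$. Let $A_k$ be the coefficient of $t^{\ell\delta_k}$ in (\ref{transfer}); no higher power occurs.

If $k=k_j$ with $1\le j\le p$, then the kernel of $\En$ is spanned by $e=e_1\wedge\cdots\wedge e_k$. Put $\hat K_{ab}=\wedge^kK_{ab}/\det_kK_{ab}$. For a reduced word $u=u_0\cdots u_{v+1}$, define
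$$Z_u=e^*\big(\hat K_{u_0u_1}\,z_1^{\En}\,\hat K_{u_1u_2}\cdots z_v^{\En}\,\hat K_{u_vu_{v+1}}\,e\big),$$
where $e^*$ takes the coefficient of $e$. This is a polynomial in $z_1,\ldots,z_v$ with constant term $1$. Let $\phi_u$ be the coefficient of $z_1\cdots z_v$ in $\log Z_u$. The next lemma is an instance of the cluster expansion of statistical mechanics.

\begin{lem}\label{cluster}
Let $k=k_j$, $1\le j\le p$, and let $K_{ab}$ $(b\ne\bar a)$ be any matrices with $\det_kK_{ab}\ne0$. The difference of the right sides of (\ref{transfer}) for $w$ and for $\bar w$ is
$$t^{\ell\delta_k}A_k\big(z^mQ_j+O(z^{m+1})\big),\qquad\text{where }Q_j=\sum_{|u|=m+2}c_u\phi_u .$$
\end{lem}
\begin{proof}
Since $m\ge1$, the coefficient $A_k=\prod_i\det_kK_{a_ia_{i+1}}$ is the same for $w$ and $\bar w$. The right side of (\ref{transfer}) is $t^{\ell\delta_k}A_kW(z,\ldots,z)$, where
$$W(z_1,\ldots,z_\ell)=\tr\big(z_1^{\En}\hat K_{a_1a_2}\cdots z_\ell^{\En}\hat K_{a_\ell a_1}\big).$$
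Consider a monomial of degree at most $m$, and let $S\subsetneq\mb{Z}/\ell$ be the set of variables that it involves. To find its coefficient in $\log W$ we may set $z_i=0$ for $i\notin S$. This replaces $z_i^{\En}$ by the rank one projection onto $e$. Then $W$ becomes a product of polynomials $Z_u$ in disjoint sets of variables, one for each maximal cyclic interval of $S$. Here $u$ is the subword consisting of the interval and its two neighboring letters.

The coefficient therefore vanishes unless $S$ is an interval, and in that case it is the corresponding coefficient of $\log Z_u$. Let $\psi_u(z)$ be the sum of the terms of $\log Z_u$ that involve all its variables, evaluated at $z_i=z$. We have shown that
$$\log W(z,\ldots,z)=\sum_{3\le|u|\le m+2}\#_u(w)\,\psi_u(z)+O(z^{m+1}).$$
Subtract the same formula for $\bar w$. Only the words of length $m+2$ remain, and for them $\psi_u=\phi_uz^m+O(z^{m+1})$.
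\end{proof}

Two facts about products of matrices are needed to show that the $Q_j$ supply the missing independent functions. For a family of matrices $(Y_a)_{a\in\mc{A}}$, with no relation assumed between $Y_a$ and $Y_{\bar a}$, we write $Y_v=Y_{v_1}\cdots Y_{v_k}$ if $v=v_1\cdots v_k$.

\begin{lem}\label{pair}
The map $Y\mapsto(Y_w,Y_{\bar w})$ from $GL_q^{\mc{A}}$ to the variety of pairs in $GL_q^2$ with equal determinants is dominant.
\end{lem}
\begin{proof}
By rescaling, it suffices to show that $(Y_w,Y_wY_{\bar w}):SL_q^{\mc{A}}\to SL_q^2$ is a submersion at some point. Let $\Sigma\cong SL_q^r$ be defined by $Y_{\bar a}=Y_a^{-1}$. At the identity, the second component has the surjective differential $(\xi_a)\mapsto2\sum_a\#_a(w)\xi_a$. It is therefore a submersion at the general point of $\Sigma$. It is constant on $\Sigma$, while the restriction of the first component to $\Sigma$ is the word map, which is generically a submersion by Borel's theorem. So the pair is a submersion at the general point of $\Sigma$.
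\end{proof}

The second fact is due to V. Arvind, P. Joglekar, P. Mukhopadhyay and S. Raja. We include the short proof.

\begin{lem}[\cite{AJMR}]\label{sparse}
A nontrivial linear combination of at most $2\ell$ distinct noncommutative monomials of degree $m$ does not vanish identically on invertible $q\times q$ matrices.
\end{lem}
\begin{proof}
As long as several monomials remain, choose a position at which they do not all agree, and keep those which carry the least frequent of the letters occurring there. After $f\le\lfloor\log_2(2\ell)\rfloor=q-1$ steps, we have $f$ positions and letters which single out one monomial. Take the matrix $Y_a$ of size $f+1$ with diagonal $y_0,\ldots,y_f$, superdiagonal $y_{1,a},\ldots,y_{f,a}$, and zeros elsewhere. The upper right entry of $Y_v$ is
$$\sum_{i_1<\cdots<i_f}y_0^{i_1-1}\,y_{1,v_{i_1}}\,y_1^{i_2-i_1-1}\cdots y_{f,v_{i_f}}\,y_f^{m-i_f}.$$
The term which records the chosen positions and letters arises from only one of our monomials, so it does not cancel. Pad the matrices with zeros and use the density of $GL_q$.
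\end{proof}

Let $\mc{K}=\{1,\ldots,N-1\}\setminus\{N-k_1,\ldots,N-k_p\}$.

\begin{prop}\label{indep}
The $N-1$ rational functions $A_k$ $(k\in\mc{K})$ and $Q_1,\ldots,Q_p$ on $GL_N^{\mc{A}}$ are algebraically independent.
\end{prop}
\begin{proof}
We exhibit a family of points on which their differentials are independent. Fix $u^*=u_0^*\cdots u_{m+1}^*$ with $c_{u^*}\ne0$. Put $\beta_a=-1$ for $a=\bar u_0^*$ and $\gamma_a=1$ for $a=u^*_{m+1}$, and let all other $\beta_a,\gamma_a$ be zero. Choose distinct numbers $\kappa_a$, $a\in\mc{A}$. Write
$$\kappa_{ab}=\kappa_b-\kappa_{\bar a},\qquad\beta_{ab}=\beta_b-\beta_{\bar a},\qquad\gamma_{ab}=\gamma_b-\gamma_{\bar a},$$
so that $\kappa_{ab}\ne0$ for $b\ne\bar a$. Let $\Pi$ be the coordinate projection onto $E_p\oplus\cdots\oplus E_1$. Let $B_j:E_{j-1}\to E_j$ and $C_j:E_j\to E_{j-1}$, $1\le j\le p$, be linear maps to be chosen later, extended by zero. For small $\theta\in\mb{C}^p$, set
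$$g_a^0=1+\sigma\Big(\kappa_a\Pi+\sum_j\theta_j(\beta_aB_j+\gamma_aC_j)\Big).$$
The products of $\sigma\Pi$ with $\sigma\Pi$, $\sigma B_j$ and $\sigma C_j$ vanish in both orders. Hence
$$K_{ab}^0:=\sigma(g^0_{\bar a})^{-1}g_b^0=\sigma+\kappa_{ab}\Pi+\sum_j\theta_j(\beta_{ab}B_j+\gamma_{ab}C_j)+O(|\theta|^2).$$

For each generator $x$, take an invertible block diagonal matrix $Y_x$, and put $g_x=g_x^0Y_x$, $g_{\bar x}=g_{\bar x}^0$ and $Y_{\bar x}=\sigma Y_x^{-1}\sigma$. The letter $a$ then has the value $g_a^0t^HY_a\sigma(g_{\bar a}^0)^{-1}$. Thus (\ref{transfer}) also holds with $K_{ab}=Y_aK_{ab}^0$, and by Lemma \ref{cluster} we may compute $A_k$ and $Q_j$ from these matrices. Let $Y_{a,j}$ be the block of $Y_a$ on $E_j$. The blocks $Y_{a,j}$ with $a\in\mc{A}$ and $j\ge1$ vary independently in $GL_q$, whereas $Y_{\bar a,0}=Y_{a,0}^{-1}$.

We first consider the $A_k$ at $\theta=0$. The compression of $K_{ab}$ to $E_p\oplus\cdots\oplus E_0$ is then block diagonal, with blocks $\kappa_{ab}Y_{a,j}$ for $j\ge1$ and $Y_{a,0}$ for $j=0$. Let $k=k_{j+1}+i$, where $0\le j\le p$ and $1\le i\le\dim E_j$. The kernel of $\En$ is $\det(E_p\oplus\cdots\oplus E_{j+1})\otimes\wedge^iE_j$, so $A_k$ is a nonzero constant times
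$$\tr\wedge^i(Y_{w,j})\prod_{j'>j}\det Y_{w,j'}.$$
The same formula with $\bar w$ gives $A_{N-k}$. Since $\det Y_{w,j}=\det Y_{\bar w,j}$, the $A_k$ with $k\in\mc{K}$ generate the same field as the $|\mc{K}|$ functions
$$\tr\wedge^iY_{w,j}\ \ (1\le i\le q),\qquad\tr\wedge^iY_{\bar w,j}\ \ (1\le i<q),\qquad\tr\wedge^iY_{w,0}\ \ (1\le i<q_0),$$
where $1\le j\le p$. These are algebraically independent, by Lemma \ref{pair} and Borel's theorem.

We next expand $Q_j$ to second order in $\theta$. The $k_j$-element sets of energy one are obtained from $\{1,\ldots,k_j\}$ by exchanging an index of $E_j$ for an index of $E_{j-1}$. They span a copy of $\mathrm{Hom}(E_j,E_{j-1})$, in which $S$ corresponds to the derivative of $\wedge^{k_j}(1+yS)e$ at $y=0$. For $K=K_{ab}$, let $K_{i,i'}$ be the block from $E_{i'}$ to $E_i$, and let $\hat K^{ii'}$ be the block of $\hat K$ from energy $i'$ to energy $i$. The blocks of $\hat K$ with $i,i'\le1$ involve only the compression considered above, whose off-diagonal blocks are $O(|\theta|)$. Expanding the minors gives
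\begin{align*}
\hat K^{10}e&=K_{j-1,j}K_{j,j}^{-1}+O(|\theta|^2),\\
e^*(\hat K^{01}S)&=\tr(K_{j,j}^{-1}K_{j,j-1}S)+O(|\theta|^2),\\
\hat K^{11}S&=K_{j-1,j-1}SK_{j,j}^{-1}+O(|\theta|).
\end{align*}
Let $u=u_0vu_{m+1}$, with $v=u_1\cdots u_m$. Modulo the $z_i^2$, every nonconstant term of $Z_u$ contains a factor $\hat K^{01}$ and a factor $\hat K^{10}$, so it is $O(|\theta|^2)$. Therefore
\begin{align*}
\phi_u&=e^*\big(\hat K^{01}_{u_0u_1}\hat K^{11}_{u_1u_2}\cdots\hat K^{11}_{u_{m-1}u_m}\hat K^{10}_{u_mu_{m+1}}e\big)+O(|\theta|^4)\\
&=\theta_j^2\,\zeta_u\,\beta_{u_0u_1}\gamma_{u_mu_{m+1}}\tr\big(B_jY_{v,j-1}C_jY_{v,j}^{-1}\big)+O(|\theta|^3),
\end{align*}
where $\zeta_u\ne0$ is a Laurent monomial in the $\kappa_{ab}$. Summing over $u$, we get
$$Q_j=\theta_j^2P_j(Y)+O(|\theta|^3),\qquad P_j(Y)=\sum_{|v|=m}\eta_v\tr\big(B_jY_{v,j-1}C_jY_{v,j}^{-1}\big),$$
where $\eta_v=\sum_{u_0,u_{m+1}}c_u\zeta_u\beta_{u_0u_1}\gamma_{u_mu_{m+1}}$.

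At most $2\ell$ of the $\eta_v$ are nonzero. Let $v^*=u_1^*\cdots u_m^*$. Since $u^*$ is reduced, $\beta_{u_0u_1^*}$ is $1$ for $u_0=u_0^*$ and $0$ otherwise. Likewise, $\gamma_{u_m^*u_{m+1}}$ is $1$ for $u_{m+1}=u^*_{m+1}$ and $0$ otherwise. Hence $\eta_{v^*}=c_{u^*}\zeta_{u^*}\ne0$. Lemma \ref{sparse}, applied to the reversed monomials in the $Y_{a,j}^{-1}$, gives a point at which $\sum_v\eta_vY_{v,j}^{-1}\ne0$. Take all $Y_{a,j-1}=1$, and choose $B_j,C_j$ so that $B_jC_j$ is a rank one matrix whose trace against this sum is nonzero. With this choice of $B_j,C_j$, the function $P_j$ is not identically zero.

Finally, choose a point $Y$ at which all $P_j$ are nonzero and at which the Jacobian matrix $L$ of $(A_k|_{\theta=0})_{k\in\mc{K}}$, with respect to suitable $|\mc{K}|$ coordinates $y$ of $Y$, is invertible. At $\theta=(\vartheta,\ldots,\vartheta)$, the Jacobian matrix of $(A_k,Q_j)$ with respect to $(y,\theta)$ is
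$$\begin{pmatrix}L+O(\vartheta)&O(1)\\ O(\vartheta^2)&2\vartheta\,\mathrm{diag}(P_j(Y))+O(\vartheta^2)\end{pmatrix}.$$
It is invertible for small $\vartheta\ne0$.
\end{proof}

\begin{prop}\label{mpos}
If $m\ge1$, then $\lct(\mc{J}_w)\ge1/(16\,\ell\log_2\ell)$.
\end{prop}
\begin{proof}
We apply Theorem \ref{crit} to the basis consisting of the $\chi_k\circ w$, $k\in\mc{K}$, and of
$$\Theta_j=(\chi_{k_j}-\chi_{N-k_j})\circ w,\qquad1\le j\le p.$$
By Lemma \ref{cluster} and Proposition \ref{indep}, their leading coefficients are $A_k$ and $A_{k_j}Q_j$, and these are algebraically independent. It remains to estimate their weights.

Substitute $X_s=g_s\tau_st^Hh_s$, and expand $\chi_k\circ w$ in the standard basis of $\wedge^k\mb{C}^N$. In each term, a letter $x_s^{\pm1}$ contributes the factor $t^{\delta_k-\En(I)}\prod_{i\in I}(\tau_s)_i$ for some set $I$. For $x_s$ one has $|I|=k$. For $x_s^{-1}$ one has $|I|=N-k$, after passing to the complement. The energies of the $\ell$ letters add up to $0$ in $\ini(\chi_k\circ w)$, and to $m$ in $\ini\Theta_j$.

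Let $\alpha$ be the $i$-th simple root of one of the factors of $G^r$. A letter contributes at most $1$ to the pairing with $\alpha^\vee$, and it contributes $1$ only if $i\in I$ and $i+1\notin I$. Suppose that this happens, and let $k'=|I|$. If $i\ge k'$, then $\En(I)\ge H_{k'}-H_i$. If $i<k'$, then $\En(I)\ge H_{i+1}-H_{k'+1}$. All blocks have size at most $2q$, so in both cases
\begin{equation}\label{energy}
\En(I)\ge\big\lfloor|i-k'|/(2q)\big\rfloor .
\end{equation}
A given letter can therefore contribute to $m_\alpha(\chi_k\circ w)$ for fewer than $4q$ values of $k$. Hence $\sum_{k\in\mc{K}}m_\alpha(\chi_k\circ w)\le4q\ell$.

Put $i'=\min(i,N-i)$ and $b_j=\lfloor|i'-k_j|/(2q)\rfloor$. Since $k_j<N/2$, inequality (\ref{energy}) shows that a letter which contributes to $m_\alpha(\Theta_j)$ has energy at least $b_j$. So $m_\alpha(\Theta_j)\le\ell$ always, and $m_\alpha(\Theta_j)\le\lfloor m/b_j\rfloor$ if $b_j\ge1$. The $k_j$ are distinct multiples of $q$, so $b_j$ takes each value at most four times. Thus
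$$\sum_jm_\alpha(\Theta_j)\le4\ell\Big(1+\sum_{b=1}^{\ell}\frac1b\Big)\le4\ell(2+\ln\ell).$$
We may take $M=4\ell(q+2+\ln\ell)$. As $\ell\ge4$ for a nontrivial word in $[\mb{F}_r,\mb{F}_r]$, we obtain $M+d\le\ell(17+7\log_2\ell)\le16\,\ell\log_2\ell$.
\end{proof}

\subsection{Integrability of word measures}
\begin{thm}\label{main}
Let $w\in\mb{F}_r$ be a nontrivial word of length at most $\ell$, where $\ell\ge2$. Let $G$ be a connected semisimple group over a local field of characteristic zero. Then
$$\epsilon_\star(w)\ge\lct(\mc{J}_w)\ge\epsilon_0:=\frac1{16\,\ell\log_2\ell}.$$
One may take $\epsilon_0=1/(12\ell)$ if $G$ has no geometric factor of type $A_n$ with $n\ge2$. One may take $\epsilon_0=1/(2\ell-2)$ if $w\notin[\mb{F}_r,\mb{F}_r]$ or if the absolute Weyl group of $G$ contains $-1$.
\end{thm}
\begin{proof}
The first inequality is Proposition \ref{integ}. For the second we may take $G$ complex, simple and simply connected. Every case is then covered by Theorem \ref{selfdual} or by one of Propositions \ref{DE}, \ref{mzero} and \ref{mpos}.
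\end{proof}

\begin{cor}\label{compact}
Let $K$ be a compact connected semisimple Lie group, or a compact open subgroup of a semisimple $p$-adic group. Let $\mu$ be its Haar probability measure, and let $\mu_w=w_*(\mu^{\otimes r})$. Then $\mu_w$ has a density in $L^{1+\epsilon}(K)$ for every $0<\epsilon<\epsilon_0$.
\end{cor}
\begin{proof}
A compact connected semisimple Lie group is the group of real points of a connected semisimple group over $\mb{R}$. In both cases, apply Theorem \ref{main} and Proposition \ref{integ} with $\Omega=K^r$.
\end{proof}

\begin{cor}
In the setting of Corollary \ref{compact}, let $0<\eta<\epsilon_0/(1+\epsilon_0)$. There is a constant $C=C(K,w,\eta)$ such that
$$\mu_w(E)\le C\mu(E)^\eta\qquad\text{and}\qquad\Big|\int\chi\,d\mu_w\Big|\le C\chi(1)^{1-2\eta}$$
for every Borel set $E\subset K$ and every irreducible character $\chi$ of $K$.
\end{cor}
\begin{proof}
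The density lies in $L^{1/(1-\eta)}$. Apply H\"older's inequality to $1_E$ and to $\chi$. Since $\|\chi\|_2=1$ and $\|\chi\|_\infty=\chi(1)$, one has $\|\chi\|_{1/\eta}\le\chi(1)^{1-2\eta}$.
\end{proof}

\begin{rem}
The exponents above are independent of the group, but we have not estimated how the norms of the densities depend on it. The factor $\log_2\ell$ enters only in type $A$, and only for words in $[\mb{F}_r,\mb{F}_r]$ in which every cyclic subword of length two occurs as often as its inverse. We do not know whether it can be removed.
\end{rem}

\begin{thebibliography}{AJMR}
\bibitem[AB]{AB} Alexeev, V., Brion, M.: {\em Stable reductive varieties II: Projective case}. Adv. Math. 184 (2004), 380--408
\bibitem[AJMR]{AJMR} Arvind, V., Joglekar, P. S., Mukhopadhyay, P., Raja, S.: {\em Randomized polynomial-time identity testing for noncommutative circuits}. Theory of Computing 15 (2019)
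\bibitem[AGL]{AGL} Avni, N., Glazer, I., Larsen, M.: {\em Fourier and small ball estimates for word maps on unitary groups}. arXiv:2402.11108
\bibitem[Bo]{Bo} Borel, A.: {\em On free subgroups of semi-simple groups}. Enseign. Math. 29 (1983), 151--164
\bibitem[Ch]{Ch} {\em Character estimates in compact Lie groups and $L^q$-mixing of word measures}. Preprint (2026), arXiv:2612.09211
\bibitem[GH]{GH} Glazer, I., Hendel, Y. I.: {\em On singularity properties of word maps and applications to probabilistic Waring type problems}. Mem. Amer. Math. Soc. 299 (2024), no. 1497
\bibitem[GHS]{GHS} Glazer, I., Hendel, Y. I., Sodin, S.: {\em Integrability of pushforward measures by analytic maps}. arXiv:2202.12446
\bibitem[KM]{KM} Koll\'ar, J., Mori, S.: {\em Birational Geometry of Algebraic Varieties}. Cambridge University Press, 1998
\bibitem[Pa]{Pa} Pasquier, B.: {\em Klt singularities of horospherical pairs}. Ann. Inst. Fourier 66 (2016), 2157--2167
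\bibitem[Po]{Po} Popov, V. L.: {\em Contraction of the actions of reductive algebraic groups}. Math. USSR-Sb. 58 (1987), 311--335
\bibitem[Sm]{Sm} Smirnov, E.: {\em Singularities of divisors on flag varieties via Hwang's product theorem}. arXiv:1609.07771
\bibitem[\c St]{Ste} \c Stefan, M. B.: {\em Indecomposability of free group factors over nonprime subfactors and abelian subalgebras}. arXiv preprint, February 2004
\bibitem[St]{St} Steinberg, R.: {\em Regular elements of semisimple algebraic groups}. Publ. Math. IH\'ES 25 (1965), 49--80
\bibitem[Ti]{Ti} Tits, J.: {\em Free subgroups in linear groups}. J. Algebra 20 (1972), 250--270
\end{thebibliography}
\end{document}
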